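\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\Av}{\mathop{\mathbb E}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Alt}{\operatorname{Alt}}

\begin{document}

\title[The number of conjugacy classes of a finite group]
{Groups of order $n$ have at least $c\log n/\log\log\log n$ conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite group of order $n\ge 16$ has at least
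$c\log n/\log\log\log n$ conjugacy classes, where $c>0$ is absolute. The best
previous bounds had denominator $(\log\log n)^{3+\epsilon}$ in general and
$\log\log n$ for solvable groups. We also show that a finite group with $k$
conjugacy classes has chief length $O(k\log\log k/\log k)$.
\end{abstract}

\maketitle

\section{Introduction}

All groups are finite, $k(G)$ is the number of conjugacy classes of $G$, and
$\log$ is the logarithm to base $2$. Problem~3 of Brauer's list \cite{Br} asks
for good lower bounds for $k(G)$ in terms of $n=|G|$. It is conjectured that
$k(G)\ge c\log n$ for an absolute constant $c>0$; see \cite{Be,Ke}.

\subsection*{Previous results}
Pyber \cite{Py} proved that $k(G)\ge c\log n/(\log\log n)^8$, and Keller
\cite{Ke} replaced $8$ by $7$. To our knowledge the best bounds so far are the
following.
\begin{itemize}
\item For all groups, $k(G)\ge c_\epsilon\log n/(\log\log n)^{3+\epsilon}$
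(Baumeister, Mar\'oti and Tong-Viet \cite{BMT}).
\item For solvable groups, $k(G)\ge c\log n/\log\log n$ (Keller \cite{Ke}).
\item For nilpotent groups, $k(G)\ge c\log n\cdot\log\log n/\log\log\log n$
(Jaikin-Zapirain \cite{JZ}).
\end{itemize}
Pyber and Keller point out that $\log n/\log\log n$ is the limit of Pyber's
approach, even for solvable groups; see the introduction of \cite{Ke}.

\subsection*{New results}
We pass this limit for all finite groups.

\begin{mainthm}\label{A}
There is an absolute constant $c>0$ such that every group $G$ of order
$n\ge16$ satisfies
\[
k(G)\ \ge\ c\,\frac{\log n}{\log\log\log n}.
\]
\end{mainthm}

This improves the main theorem of \cite{BMT}, and it is new for solvable groups
too. We do not prove the conjectured logarithmic bound: a factor
$\log\log\log n$ remains.

The chief length of $G$ is trivially less than $k(G)$. The main step towards
Theorem~\ref{A} is a sublinear bound, which for $p$-groups is due to
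Jaikin-Zapirain \cite{JZ}.

\begin{mainthm}\label{B}
A group with $k\ge4$ conjugacy classes has chief length
$O(k\log\log k/\log k)$.
\end{mainthm}

In particular, the super-logarithmic bound known for nilpotent groups holds for
all groups whose abelian chief factors have bounded order.

\begin{maincor}\label{C}
There is an absolute constant $c>0$ such that, if $|G|=n\ge16$ and every
abelian chief factor of $G$ has order at most $b$, where $b\ge2$, then
\[
k(G)\ \ge\ c\,\frac{\log n}{\log b}\cdot\frac{\log\log n}{\log\log\log n}.
\]
\end{maincor}

\subsection*{Method}
Put $k=k(G)$. Results of Pyber and Keller reduce the problem to the chief
factors of $G$ inside one normal $p$-subgroup. Each such factor $W$ accounts
for a certain number $\kappa(W)$ of classes of $G$. In
Section~\ref{s:linear} we show that $\log|W|\le\kappa(W)+O(\log k)$. It then
remains to bound the number of factors. In Section~\ref{s:harmonic} we bound
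$k$ below by a harmonic sum, and deduce that an elementary abelian normal
section contains only $O(k/\log k)$ chief factors. In Section~\ref{s:cover} we
show that only $O(\log\log k)$ such sections matter.

The idea of bounding class numbers through average element orders is taken from
\cite{JZ}. So is the use of central elements of large order and of powerful
subgroups in Section~\ref{s:cover}. Bounding a number of blocks through orbits
on the power set follows \cite{Py}. Our proof depends on the classification of
finite simple groups.

\section{Preliminaries}

All implied constants are absolute; in particular they do not depend on the
prime $p$. We write $\Av_{x\in H}$ for the average over $H$, and $o(x)$ for the
order of $x$. A \emph{normal section} of $G$ is a quotient $M/N$ with
$N\le M$ both normal in $G$. Its \emph{length} $\ell(M/N)$ is the number of
factors in a $G$-chief series from $N$ to $M$. Clearly $\ell(M/N)<k(G)$. We use
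freely the standard facts
\[
k(G)=\Av_{x\in G}|C_G(x)|,\qquad k(G/N)\le k(G),\qquad k(H)\le|G:H|\,k(G).
\]

We quote the following results.

\begin{enumerate}
\item[(F1)] If $G$ has trivial solvable radical, then
$\log|G|=O((\log k(G))^7)$ \cite[Lemma~4.7]{Py}.

\item[(F2)] There is $\beta>0$ such that $k(G)\ge|G|^\beta$ for all solvable
$G$ with $\Phi(G)=1$ \cite[Theorem~B]{Ke}.

\item[(F3)] There is $c>0$ with the following property. A permutation group of
degree $h$ with no composition factor $\Alt(a)$, $a>t\ge5$, has at least
$2^{ch/t}$ orbits on subsets \cite[Theorem~1]{BP}.

\item[(F4)] Let $T$ be a nonabelian simple group. Then $\Out(T)$ and the Schur
multiplier of $T$ have order $O(\log|T|)$. Suppose that $T$ is of Lie type, of
untwisted rank $r$ over $\F_q$. (We count the Tits group as sporadic.) Then,
for an absolute constant $0<c\le1$:
\begin{itemize}
\item $|T|\le q^{O(r^2)}$, and $T$ embeds in $\GL_m(\Fb_q)$ with $m=O(r^2)$;
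\item every nontrivial projective representation of $T$ in characteristic
prime to $q$ has degree at least $q^c$;
\item if $r\le8$, then $k(T)\ge|T|^c$;
\item if $r>8$, then $T$ has a section $\Alt(\lfloor r/2\rfloor)$ (from the
Weyl group), and every quasisimple cover of $T$ contains a quotient of
$\SL_3(q)$ by a central subgroup (in a Levi subgroup).
\end{itemize}
See \cite[Chapter~5]{KL}, and \cite{LS} and \cite{FG} for the second and third
items.

\item[(F5)] Let $N$ be a $p$-group. The subgroups
$J_m(N)=\prod_{ip^j\ge m}\gamma_i(N)^{p^j}$ satisfy $[J_m,J_m]\le J_{2m}$ and
$J_m^p\le J_{pm}$ \cite[Chapter~11]{DDMS}.

\item[(F6)] Let $M$ be a $p$-group with $[M,M]\le M^{p^2}$, so that $M$ is
powerful. Put $M_i=M^{p^i}$. Then $M_i^{p^j}=M_{i+j}$ and
$[M_i,M_j]\le M_{i+j+1}$ \cite[Proposition~1.16 and Theorem~2.7]{DDMS}.
\end{enumerate}

The first lemma is contained in the arguments of \cite{Py,Ke}.

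\begin{lem}\label{l:w}
There is an absolute constant $c_0\ge20$ with the following property. Let
$k\ge\max(2,k(G))$, and put
\[
w=c_0(\log k)^7 .
\]
Then $|G:F(G)|\le2^w$. Every normal section centralized by $F(G)$, and in
particular every chief factor, has order at most $2^w$.
\end{lem}

\begin{proof}
Let $R$ be the solvable radical. By (F1), $\log|G:R|=O((\log k)^7)$. By (F2),
$|R:\Phi(R)|^\beta\le k(R)\le k|G:R|$. Since $\Phi(R)\le F(G)$, we get
$\log|G:F(G)|=O((\log k)^7)$. A normal section centralized by $F(G)$ is a union
of at most $k$ orbits of $G$, each of size at most $|G:F(G)|$.
\end{proof}

For a finite $\F_pG$-module $W$, let $\kappa(W)$ be the number of $G$-orbits on
\[
\{(t,v):\ t\in G\text{ is a $p'$-element},\ \ 0\ne v\in C_W(t)\}.
\]
Thus $G$ has at most $\kappa(W)$ orbits on nonzero vectors, and at most
$\kappa(W)$ classes of $p'$-elements that fix a nonzero vector. Since
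$p'$-elements of a quotient lift to $p'$-elements, $\kappa(W)$ does not increase
when we factor out a normal subgroup acting trivially on $W$.

\begin{lem}\label{l:kappa}
Let $W_1,\dots,W_\ell$ be the factors of a $G$-chief series of a normal
$p$-subgroup of $G$. Then $\sum_b\kappa(W_b)\le k(G)$.
\end{lem}

\begin{proof}
Write $W_b=M/N$ and let $(t,v)$ be a pair as above. By coprime action, $v=yN$
for some $y\in C_M(t)$. The element $ty$ has $p'$-part $t$ and $p$-part
$y\in M\setminus N$. So its conjugacy class determines both $b$ and the orbit
of $(t,v)$.
\end{proof}

\section{Modules with small $\kappa$}\label{s:linear}

Fix a prime $p$. Call a group $Y$ \emph{$m$-tame} if it has normal subgroups
$Y_1\le Y_0$ such that $|Y_1|\le2^m$, $|Y:Y_0|\le2^m$, and $Y_0/Y_1$ embeds in
$\GL_m(\Fb_p)$. Subgroups of $m$-tame groups are $m$-tame. The direct product of
an $m$-tame group and an $m'$-tame group is $(m+m')$-tame.

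\begin{lem}\label{l:tame}
Let $m,e\ge2$ be integers and let $Y$ be $m$-tame.
\begin{enumerate}
\item[(a)] An abelian $p'$-subgroup $B$ that meets at most $K$ classes of $Y$
has order at most $8^m\,m!\,K$.
\item[(b)] $Y$ has at most $2^{(m\log e)^{O(1)}}$ classes of $p'$-elements of
order at most $e$.
\item[(c)] If all $p'$-elements of $Y$ have order at most $e$, then
$|Y:O_p(Y)|\le2^{(m\log e)^{O(1)}}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The group $B_0=B\cap Y_0$ has index at most $2^m$ in $B$, and it meets at
most $2^mK$ classes of $Y_0$. Its image in $\GL_m(\Fb_p)$ is diagonalizable, and
conjugate diagonal matrices differ by a permutation of their entries. So each
class of $Y_0$ contains at most $2^mm!$ elements of $B_0$.

(b) Suppose first that $Y$ is an $r$-group for a prime $r\ne p$, and let
$f\le e$. We claim that the solutions of $y^f=1$ form at most
$\sigma=4^m(m!)^{m+1}e^m$ classes. At most $2^m$ classes of $Y$ lie over each
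class of $Y/Y_1$. So, at the cost of a factor $2^m$, we may assume $Y_1=1$. Then
$Y_0$ is a monomial group, and it has a diagonal normal subgroup $D_0$ of index
dividing $m!$. The subgroup $D=\langle y^{m!}:y\in Y_0\rangle$ is normal in $Y$
and lies between $D_0^{m!}$ and $D_0$. Hence $D$ is abelian of rank at most $m$,
and $|Y:D|\le2^m(m!)^{m+1}$. If $y^f=1$, then the $D$-classes of solutions in
the coset $yD$ correspond to the elements of $H^1(C_f,D)$, where a generator of
$C_f$ acts as $y$. This group is a section of $D$ annihilated by $f$, so it has
order at most $e^m$. The claim follows.

In general, a $p'$-element of order $f\le e$ is the product of its at most
$\log e$ commuting parts of prime power order. Choose these parts in turn. Up
to conjugacy in the centralizer of the earlier parts, each lies in a fixed
Sylow subgroup of that centralizer, and this Sylow subgroup is $m$-tame. So the
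number of classes in (b) is at most $e\sigma^{\log e}$.

(c) All eigenvalues of elements of $Y_0/Y_1$ are roots of unity of order at
most $e$, and there are at most $e^2$ such roots. Let $I$ be the group induced
by $Y_0/Y_1$ on a composition factor of $\Fb_p^{\,m}$ of dimension $d$. The
elements of $I$ have at most $e^{2m}$ different traces. By Burnside's theorem,
$I$ contains a basis $g_1,\dots,g_{d^2}$ of the matrix algebra. An element
$g\in I$ is determined by the traces of the $gg_i$, so $|I|\le e^{2md^2}$.
Therefore $Y_2/Y_1=O_p(Y_0/Y_1)$ has index at most $e^{2m^3}$ in $Y_0/Y_1$.

Let $U$ be a Sylow $p$-subgroup of $Y_2$. Then $Y_2=UY_1$, so $C_U(Y_1)$ is
normal in $Y_2$ and lies in $O_p(Y)$. Its index in $Y_2$ is at most
$|Y_1|\,|\Aut(Y_1)|\le2^{m+m^2}$.
\end{proof}

For the rest of this section let $K\ge4$ be real and put $\lambda=\log K$. A
quantity is \emph{small} if it is at most $2^{\lambda^{O(1)}}$. An irreducible
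module $W$ over $\F_p$ is \emph{$K$-bounded} if $\log|W|\le K$ and
$\kappa(W)\le K$.

\begin{prop}\label{p:structure}
Let $W$ be a faithful, irreducible, $K$-bounded $\F_pX$-module. Then $X$ has
normal subgroups $X_1\le X_0$ such that $|X_1|$ and $|X:X_0|$ are small and
\[
X_0/X_1\cong B\times T_1\times\dots\times T_s .
\]
Here $B$ is an abelian $p'$-group of rank at most $\lambda^{O(1)}$, we have
$s\le\lambda^{O(1)}$, and each $T_i$ is simple of Lie type in characteristic $p$
and of rank at most $8$. In particular, $X$ is $\lambda^{O(1)}$-tame.
\end{prop}

\begin{proof}
\emph{Step 1. If $\Alt(a)$ is a section of $X$, then $a=O(\lambda^3)$.}

Let $r_1,\dots,r_g$ be the first $g=\lfloor\lambda\rfloor+1$ odd primes other
than $p$. Then $\sum r_i=O(\lambda^3)$. Suppose that $a\ge2\sum r_i$. Then
$D=\prod_i(C_{r_i}\times C_{r_i})$ is a section of $X$. Take $H\le X$ minimal
with a quotient isomorphic to $D$. The kernel lies in $\Phi(H)$, so $H$ is
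nilpotent. Its Sylow $r_i$-subgroup is noncyclic of odd order, and so contains
$C_{r_i}\times C_{r_i}$. Thus we may regard $D$ as a subgroup of $X$.

Now $D$ induces a cyclic group on an irreducible $D$-submodule of $W$. The
kernel of this action therefore has order divisible by $r_1\cdots r_g$, and it
contains elements of $2^g>K$ different orders. This contradicts
$\kappa(W)\le K$.

\smallskip
\emph{Step 2. There is an integer $h=O(\lambda^4)$ such that, for every
$N\trianglelefteq X$, the module $W$ has at most $h$ homogeneous
$N$-components.}

The group $X$ permutes the components, and every set of components is the
support of a vector. So $X$ has at most $K+1$ orbits on such sets. Now apply
(F3) and Step~1.

Over $\Fb_p$, the irreducible constituents of one homogeneous component are
Galois conjugate, and so have the same kernel. Since $\dim W\le K$, we obtain:
\begin{enumerate}
\item[$(*)$] every $N\trianglelefteq X$ has a family of at most $h$ irreducible
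representations over $\Fb_p$, each of degree at most $K$, whose kernels
intersect trivially.
\end{enumerate}

\smallskip
\emph{Step 3. Let $A$ be a maximal abelian normal subgroup of $X$, and let $E$
be the product of the components (subnormal quasisimple subgroups) of $X$. Then
$|X:AE|$ is small.}

As $O_p(X)=1$, the Fitting subgroup of $X$ is a $p'$-group. By $(*)$, $A$ has
rank at most $h$. Put $C=C_X(A)$. The subalgebra of $\operatorname{End}(W)$
spanned by $A$ is a product of at most $h$ fields, each of degree at most $K$.
The group $X/C$ acts faithfully on it, so $|X:C|\le h!\,K^h$.

By maximality, $A$ contains every abelian normal subgroup of $X$ that lies in
$C$. Hence $Q=F(C)$ has centre $A$. If $Q$ had class $d\ge3$, then
$\gamma_{d-1}(Q)$ would be abelian and not central in $Q$, which is impossible.
So $Q$ has class at most $2$. In an irreducible representation of $Q$ of degree
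$f$ over $\Fb_p$, the centre of the image therefore has index $f^2$. By $(*)$,
$|Q:A|\le K^{2h}$. It follows that
\[
|C:C_C(Q)|\le|\Aut(Q/A)|\,|\Hom(Q/A,A)|\le|Q:A|^{\log|Q:A|+h}
\]
is small.

An irreducible representation of $E$ over $\Fb_p$ is a tensor product of
representations of the components. If its degree is at most $K$, then at most
$\lambda$ components act nontrivially. So by $(*)$ there are at most $h\lambda$
components. Each has order at most $|\GL(W)|\le2^{K^2}$. By (F4), $|Z(E)|$ and
$|\Out(E)|$ are small.

We have $E\le C$ and $F^*(C)=QE$. The elements of $C$ that centralize $Q$ and
induce inner automorphisms on $E$ form a subgroup of small index in $X$. This
subgroup lies in $E\,C_C(QE)=E\,Z(QE)\le EA$.

\smallskip
\emph{Step 4. $X$ is $\lambda^{O(1)}$-tame.}

By Step~1 and (F4), alternating components have degree $O(\lambda^3)$, and
components of Lie type have rank $O(\lambda^3)$. A component of Lie type over
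$\F_q$ with $p\nmid q$ has $q\le K^{O(1)}$, by $(*)$ and (F4). So every component
that is not of Lie type in characteristic $p$ has small order.

Let $L$ be the product of the components of Lie type in characteristic $p$.
Then $|X:AL|$ and $|Z(L)|$ are small. Also $A\cap L=Z(L)$, so
\[
AL/Z(L)\cong A/Z(L)\times L/Z(L).
\]
By (F4), this group embeds in $\GL_m(\Fb_p)$ for some $m\le\lambda^{O(1)}$.

\smallskip
\emph{Step 5. The components of $L$ of rank greater than $8$ have small order.}

Let such a component be defined over $\F_q$. By (F4), it contains an image $D$
of the diagonal subgroup of $\SL_3(q)$ with $|D|\ge(q-1)^2/3$. On an irreducible
$D$-submodule of $W$, the group $D$ induces a cyclic group of order dividing
$q-1$. The kernel is an abelian $p'$-group of order at least $(q-1)/3$, and it
meets at most $K$ classes of $X$. By Step~4 and Lemma~\ref{l:tame}(a), $q$ is
small. Since the rank is $O(\lambda^3)$, the component has small order.

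\smallskip
Finally, let $L_0$ be the product of the components of $L$ of rank at most $8$.
Then $X_0=AL_0$ and $X_1=Z(L_0)$ have the required properties.
\end{proof}

\begin{cor}\label{c:size}
If $W$ is an irreducible $\F_pG$-module and $k\ge\max(2,k(G))$, then
\[
\log|W|\le\kappa(W)+O(\log k).
\]
\end{cor}

\begin{proof}
Put $K=\log|W|$. We may assume that $K>\kappa(W)$ and that $K$ exceeds a large
absolute constant. Apply Proposition~\ref{p:structure} to $X=G/C_G(W)$. Small
quantities are $|W|^{o(1)}$ as $K\to\infty$. Counting orbits gives
$|X|\ge(|W|-1)/K$, so $|X_0/X_1|\ge|W|^{1-o(1)}$. With $c$ as in (F4),
\[
k\ge k(X)\ge\frac{k(X_0/X_1)}{|X:X_0|}\ge\frac{|X_0/X_1|^c}{|X:X_0|}
\ge|W|^{c-o(1)}.\qedhere
\]
\end{proof}

For $x\in G$, let $\delta_W(x)$ be the algebraic multiplicity of $1$ as an
eigenvalue of $x$ on $W$. Equivalently, $\delta_W(x)=\dim C_W(t)$, where $t$ is
the $p'$-part of $x$. The bounds in the next proposition do not depend on the
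number of modules.

\begin{prop}\label{p:family}
Let $\mathcal W$ be a nonempty finite family of $K$-bounded irreducible
$\F_pG$-modules, and put $\Delta(x)=(\delta_W(x))_{W\in\mathcal W}$.
\begin{enumerate}
\item[(a)] The number of values of $\Delta$ on $G$ is small.
\item[(b)] Let $S$ be the stabilizer in $G$ of a nonzero vector of some member
of $\mathcal W$. Then $S$ has a normal subgroup $S_0$ of small index such that
$\Delta$ is constant on each coset of $S_0$ in $S$.
\end{enumerate}
\end{prop}

\begin{proof}
We may factor out the common kernel of the modules, which in (b) lies in $S$.
We may then assume $G\ne1$. Choose a minimal subfamily $W_1,\dots,W_s$ whose
kernels $C_1,\dots,C_s$ intersect trivially. Then $N_i=\bigcap_{j\ne i}C_j$ is
nontrivial and embeds as a normal subgroup in the irreducible group $G/C_i$. So
it contains a $p'$-element $t_i\ne1$. The $t_i$ commute, because the $N_i$
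intersect pairwise trivially.

For $I\subseteq\{2,\dots,s\}$, the $p'$-element $\prod_{i\in I}t_i$ acts
nontrivially on $W_i$ exactly when $i\in I$. These elements are pairwise
nonconjugate and act trivially on $W_1$. Hence $2^{s-1}\le K$. Since $G$ embeds
in $\prod_iG/C_i$, Proposition~\ref{p:structure} shows that $G$ is
$\lambda^{O(1)}$-tame.

Suppose that a $p'$-element $t$ fixes a nonzero vector of some
$W\in\mathcal W$. Then $\langle t\rangle$ meets at most $K$ classes of $G$, so
$o(t)$ is small by Lemma~\ref{l:tame}(a). The value $\Delta(x)$ depends only on
the class of the $p'$-part of $x$, and it is zero unless that $p'$-part is such
an element $t$. So (a) follows from Lemma~\ref{l:tame}(b).

For (b), take $S_0=O_p(S)$. All $p'$-elements of $S$ have small order, so
$|S:S_0|$ is small by Lemma~\ref{l:tame}(c). The group $S_0$ acts trivially on
every $S$-composition factor of every $W\in\mathcal W$. So the characteristic
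polynomial of $x\in S$ on $W$ depends only on $xS_0$.
\end{proof}

\section{Elementary abelian sections}\label{s:harmonic}

Let $V$ be an elementary abelian normal $p$-subgroup of $G$, written
additively. Fix a $G$-chief series $V=V_0>V_1>\dots>V_\ell=0$. Put
$W_b=V_{b-1}/V_b$ and $\delta_b=\delta_{W_b}$, and choose vectors
$v_a\in V_{a-1}\setminus V_a$. For $1\le a\le j\le\ell$, let $H_{a,j}$ be the
stabilizer in $G$ of $v_a+V_j\in V/V_j$, and put
\[
D_{a,j}(x)=\delta_a(x)+\delta_{a+1}(x)+\dots+\delta_j(x).
\]
Note that $H_{a,a}\ge H_{a,a+1}\ge\cdots$, and that $\delta_a(x)\ge1$ for
$x\in H_{a,a}$.

\begin{lem}\label{l:harmonic}
We have
\[
\sum_{a=1}^{\ell}\ \sum_{j=a}^{\ell}\ \Av_{x\in H_{a,j}}
\frac{\delta_j(x)}{D_{a,j}(x)}\ \le\ 2k(G).
\]
\end{lem}

\begin{proof}
Let $\pi_{a,j}$ be the permutation character of $G$ on the orbit of $v_a+V_j$.
By Frobenius reciprocity, the left side is the average over $x\in G$ of
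\[
f(x)=\sum_{j=1}^\ell\delta_j(x)\sum_{a=1}^j\frac{\pi_{a,j}(x)}{D_{a,j}(x)},
\]
where terms with $\pi_{a,j}(x)=0$ are omitted. It suffices to show that
$f(x)\le2|C_G(x)|$ for every $x$.

Put $s=\dim C_V(x)$ and $D=D_{1,\ell}(x)$. If $s=0$, then $f(x)=0$, so let
$s\ge1$. The generalized $1$-eigenspace of $x$ on $V$ has dimension $D$ and
consists of $s$ Jordan blocks. Each block has size at most $o(xV)$, the order of
$x$ modulo $V$. Hence
\begin{equation}\label{e:cent}
|C_G(x)|\ \ge\ o(xV)\,|C_V(x)|\ \ge\ D\,p^s/s .
\end{equation}

Fix $j$. For $1\le a\le j+1$, let $s_a$ be the dimension of the fixed space of
$x$ on $V_{a-1}/V_j$. Then $s\ge s_1\ge\dots\ge s_{j+1}=0$. (For the first
inequality, compare the cokernels of $x-1$ on $V$ and on $V/V_j$.) For $a\le j$
we have $s_a\le D_{a,j}(x)$. The orbit of $v_a+V_j$ lies in $V_{a-1}/V_j$ and
avoids $V_a/V_j$, so $\pi_{a,j}(x)\le p^{s_a}-p^{s_{a+1}}$. Using
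$s\le i(s-i+1)$ for $1\le i\le s$, we get
\[
\sum_{a=1}^j\frac{\pi_{a,j}(x)}{D_{a,j}(x)}
\le\sum_{i=1}^s\frac{p^i-p^{i-1}}{i}
\le\frac{p^s}{s}\Bigl(1-\frac1p\Bigr)\sum_{r\ge0}\frac{r+1}{p^r}
\le\frac{2p^s}{s}.
\]
Multiply by $\delta_j(x)$, sum over $j$, and apply \eqref{e:cent}.
\end{proof}

If $G$ is a $p$-group, then every $\delta_b$ is identically $1$, and the sum over
$j$ in Lemma~\ref{l:harmonic} is a harmonic sum. In general
Proposition~\ref{p:family} lets us recover a sum of the same size.

\begin{prop}\label{p:elementary}
Let $k\ge\max(2,k(G))$. Every elementary abelian normal section of $G$ has
length $O(k/\log k)$.
\end{prop}

\begin{proof}
Passing to a quotient, we may assume that the section is a normal subgroup $V$,
and we use the notation above. We may also assume that $k$ exceeds a large
absolute constant and that $\ell\ge k/\log k$. Let $w$ be as in
Lemma~\ref{l:w}. Then $\delta_b(x)\le\log|W_b|\le w$ for all $b$ and $x$, and
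$k/w\le\ell/20$.

Call a quantity \emph{moderate} if it is at most $2^{(\log\log k)^{O(1)}}$. If
the parameter $K$ of Section~\ref{s:linear} is moderate, then so is every small
quantity. All intervals below are intervals of integers.

\smallskip
\emph{Step 1. Two sets of indices.}
Put $\mathcal B=\{b:\kappa(W_b)\le w\}$. By Lemma~\ref{l:kappa}, at most
$\ell/20$ indices lie outside $\mathcal B$. For $x\in G$, put
\[
Y_x=\{b\in\mathcal B:\delta_b(x)>0\}.
\]
By Proposition~\ref{p:family}(a) with $K=w$, the number $\nu$ of distinct sets
$Y_x$ is moderate. Put
\[
\theta=\frac1{20\nu},\qquad Z=\{b:\kappa(W_b)>w^2/\theta\}.
\]
Then $Z\cap\mathcal B=\emptyset$, and Lemma~\ref{l:kappa} gives
$|Z|\le(\theta/w)(\ell/20)$.

\smallskip
\emph{Step 2. Good indices.}
Call $a$ \emph{good} if $a\in\mathcal B$, $a\le\ell/2$, and the following hold
for all $j\in[a,\ell]$:
\begin{enumerate}
\item[(i)] $|Y_x\cap[a,j]|\ge\theta(j-a+1)$ for every $x$ with $a\in Y_x$;
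\item[(ii)] $|Z\cap[a,j]|\le(\theta/w)(j-a+1)$.
\end{enumerate}
We claim that there are at least $\ell/4$ good indices.

Fix one of the sets $Y=Y_x$. Take the least $a\in Y$ at which (i) fails for $Y$,
together with an interval $[a,j]$ witnessing the failure. Repeat with the least
such index greater than $j$, and so on. This covers all the failing points of
$Y$ by disjoint intervals, in each of which $Y$ has density less than $\theta$.
So $Y$ has at most $\theta\ell$ failing points. Hence (i) excludes at most
$\nu\theta\ell=\ell/20$ indices.

In the same way, the indices at which (ii) fails are covered by disjoint
intervals in which $Z$ has density greater than $\theta/w$. The total length of
these intervals is at most $|Z|w/\theta\le\ell/20$. So at least
$\lfloor\ell/2\rfloor-3\ell/20\ge\ell/4$ indices are good.

\smallskip
\emph{Step 3. The contribution of a good index.}
Fix a good index $a$ and put $S=H_{a,a}$. For $x\in S$ and $j\in[a,\ell]$, put
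\[
U_j(x)=\sum_{b\in[a,j]\setminus Z}\delta_b(x).
\]
Since $a\in Y_x$, conditions (i) and (ii) give
\begin{equation}\label{e:U}
\theta(j-a+1)\le U_j(x)\le w(j-a+1),\qquad D_{a,j}(x)\le2U_j(x).
\end{equation}
Let $u=\lceil w/\theta\rceil$ and $j_0=a+u-1$. As $u$ is moderate, $j_0<\ell$.
For $j>j_0$ we have $U_{j-1}(x)\ge w$, and so $U_j(x)\le2U_{j-1}(x)$. Therefore
\begin{equation}\label{e:log}
\frac{\delta_j(x)}{D_{a,j}(x)}\ \ge\ \frac{U_j(x)-U_{j-1}(x)}{4U_{j-1}(x)}
\ \ge\ \frac14\ln\frac{U_j(x)}{U_{j-1}(x)}\qquad(j>j_0).
\end{equation}

Apply Proposition~\ref{p:family}(b) to the family $(W_b)_{b\notin Z}$, with
$K=w^2/\theta$, and to the vector $v_a+V_a\in W_a$. We obtain
$S_0\trianglelefteq S$ of moderate index such that every $U_j$ is constant on
the cosets of $S_0$. So the right side of \eqref{e:log} has the same average over
$H_{a,j}$ as over $H_{a,j}S_0$.

The subgroups $H_{a,j}S_0$ decrease as $j$ increases. Hence $(j_0,\ell]$ splits
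into $R$ intervals, where
\[
R\le1+\log|S:S_0|\le(\log\log k)^{O(1)},
\]
on each of which $H_{a,j}S_0$ is a fixed group $H$. On such an interval
$(j',j'']$ the logarithms telescope. By \eqref{e:log} and \eqref{e:U},
\[
\sum_{j'<j\le j''}\ \Av_{x\in H_{a,j}}\frac{\delta_j(x)}{D_{a,j}(x)}
\ge\frac14\Av_{x\in H}\ln\frac{U_{j''}(x)}{U_{j'}(x)}
\ge\frac14\Bigl(\ln\frac{j''-a+1}{j'-a+1}-\ln\frac w\theta\Bigr).
\]
Adding these inequalities gives
\[
\sum_{j=a}^\ell\ \Av_{x\in H_{a,j}}\frac{\delta_j(x)}{D_{a,j}(x)}
\ge\frac14\Bigl(\ln\frac{\ell}{2u}-R\ln\frac w\theta\Bigr)
\ge\frac14\ln k-(\log\log k)^{O(1)}\ge\frac18\ln k .
\]

Summing over the good indices and applying Lemma~\ref{l:harmonic}, we obtain
$\ell\ln k/32\le2k$.
\end{proof}

\section{Normal $p$-subgroups}\label{s:cover}

\begin{lem}\label{l:exponent}
Let $k\ge k(G)$, and let $A$ be an abelian normal section of $G$ of $p$-power
order, written additively. Then
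\[
\ell(p^iA/p^{i+1}A)\le2k\,p^{-i/2}\qquad\text{for all }i\ge0.
\]
\end{lem}

\begin{proof}
Write $\ell_i$ for the left side. The case $i=0$ is trivial. Multiplication by
$p$ shows that $\ell_i\ge\ell_{i+1}$. So it suffices to prove that
$\ell_{2e-1}\le2k/p^e$ for $e\ge1$.

Passing to a quotient, assume that $A\trianglelefteq G$ and $p^{2e}A=0$. Put
$B=p^eA$ and $\Omega=\{y\in A:p^ey=0\}$, so that $B\le\Omega$. For $x\in G$,
\[
|C_G(x)|\ge o(xB)\,|C_B(x)|\ge o(x\Omega)\,|C_B(x)|.
\]
Averaging over $G$ gives
\begin{equation}\label{e:avg}
k\ \ge\ \sum_v\ \Av_{x\in C_G(v)}o(x\Omega),
\end{equation}
where $v$ runs over representatives of the $G$-orbits on $B$.

Suppose that $v=p^ey$ has order $p^e$. Then $z=y\Omega$ is a central element of
order $p^e$ in $C_G(v)/\Omega$. Suppose that two elements of one coset of
$\langle z\rangle$ both have order not divisible by $p^e$. Then they differ by
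an element of $\langle z^p\rangle$. So at least half of the elements of
$C_G(v)/\Omega$ have order divisible by $p^e$, and $v$ contributes at least
$p^e/2$ to \eqref{e:avg}.

Multiplication by $p^{e-1}$ maps the set of such $v$ equivariantly onto
$p^{2e-1}A\setminus\{0\}$. So these $v$ form at least $\ell_{2e-1}$ orbits.
\end{proof}

\begin{prop}\label{p:length}
Let $k\ge\max(4,k(G))$ and $P=O_p(G)$. Then $\ell(P)=O(k\log\log k/\log k)$.
\end{prop}

\begin{proof}
Let $w$ be as in Lemma~\ref{l:w}. The lower central factors of $P$ are
centralized by $F(G)$, so each has length at most $w$. Put
$r=\lceil k/(w\log k)\rceil$ and $N=\gamma_r(P)$. Then
\[
\ell(P/N)\le(r-1)w\le k/\log k .
\]
The class of $P$ is less than $k$, and $\gamma_i(N)\le\gamma_{ri}(P)$. So $N$ has
class at most $d=\lceil w\log k\rceil$. Note that $\log d=O(\log\log k)$. It
remains to bound $\ell(N)$.

\smallskip
\emph{Case 1: $p>(\log k)^2$.}
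The derived series of $N$ has $O(\log\log k)$ factors. For each factor $A$,
Proposition~\ref{p:elementary} gives $\ell(A/pA)=O(k/\log k)$, and
Lemma~\ref{l:exponent} gives $\ell(pA)=O(k/\sqrt p)=O(k/\log k)$. The result
follows.

\smallskip
\emph{Case 2: $p\le(\log k)^2$.}
Let $q$ be the least power of $p$ greater than $pd$, and put $M=N^q$. Then
$\log(dq)=O(\log\log k)$. In the notation of (F5), $J_m(N/M)=1$ for $m>dq$. So
the subgroups $J_{2^i}(N/M)$ form a characteristic series of $N/M$ with
$O(\log\log k)$ elementary abelian factors. By Proposition~\ref{p:elementary},
$\ell(N/M)=O(k\log\log k/\log k)$.

We claim that $[M,M]\le M^{p^2}$. Let $x\in N$ and $y\in M$, and put
$z=[x,y]\in M$. The Hall--Petrescu formula \cite[Appendix~A]{DDMS} gives
\[
x^qz^q=(xz)^q\prod_{i=2}^qc_i^{\binom qi},\qquad
c_i\in\gamma_i(\langle x,z\rangle)\le M .
\]
Here $c_i=1$ for $i>d$. As $d<q/p$, we have $p^2\mid\binom qi$ for
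$1\le i\le d$. Hence $(x^q)^y=(xz)^q\equiv x^q$ modulo $M^{p^2}$. The elements
$x^q$ generate $M$, so the claim follows.

Put $M_h=M^{p^h}$. By (F6), $M_h/M_{h+1}$ is elementary abelian. Also
$A=M_{\lceil h/2\rceil}/M_{h+1}$ is abelian, with
$p^{\lfloor h/2\rfloor}A=M_h/M_{h+1}$. So Lemma~\ref{l:exponent} gives
\[
\ell(M_h/M_{h+1})\le2k\cdot2^{-(h-1)/4}.
\]
Let $h_0=\lceil4\log\log k\rceil$. Summing over $h\ge h_0$, we get
$\ell(M_{h_0})=O(k/\log k)$. Each of the $h_0$ remaining factors $M_h/M_{h+1}$
has length $O(k/\log k)$ by Proposition~\ref{p:elementary}.
\end{proof}

\section{Proofs of the main results}

Put $k=\max(4,k(G))$, and let $w$ be as in Lemma~\ref{l:w}. The group $G$ has at
least $1+\ell(O_p(G))$ orbits on $O_p(G)$, and $F(G)$ is the direct product of
the subgroups $O_p(G)$. Hence
\[
\prod_p\bigl(1+\ell(O_p(G))\bigr)\le k .
\]
So at most $\log k$ of these subgroups are nontrivial, and at most one has
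length greater than $\sqrt k$. Let $P=O_p(G)$ be one of greatest length. By
Lemma~\ref{l:w},
\begin{equation}\label{e:top}
\log|G:P|\le w+w\sqrt k\log k=O(k^{2/3}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{B}]
We have $\ell(G)\le\log|G:P|+\ell(P)$. Apply \eqref{e:top} and
Proposition~\ref{p:length}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $W_1,\dots,W_{\ell(P)}$ be the factors of a $G$-chief series of $P$. By
Corollary~\ref{c:size}, Lemma~\ref{l:kappa} and Proposition~\ref{p:length},
\[
\log|P|=\sum_b\log|W_b|\le\sum_b\kappa(W_b)+O\bigl(\ell(P)\log k\bigr)
=O(k\log\log k).
\]
With \eqref{e:top}, this gives
\[
\log n=O(k\log\log k).
\]
Note that $k\le2k(G)$. If $k\ge\log n$, there is nothing to prove. Otherwise
$\log\log k\le\log\log\log n$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
We have $\log|P|\le\ell(P)\log b$. So \eqref{e:top} and
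Proposition~\ref{p:length} give
\[
\log n=O\Bigl(\log b\cdot\frac{k\log\log k}{\log k}\Bigr).
\]
We may assume that $n$ is large. Then $k\ge\sqrt{\log n}$ by Theorem~\ref{A}, and
so $\log\log k/\log k=O(\log\log\log n/\log\log n)$.
\end{proof}

\end{document}
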